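# Three-dimensional forest fires

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every dimension $d\ge3$, removing the infinite cluster of slightly supercritical bond percolation from $\mathbb Z^d$ changes the critical probability by an arbitrarily small amount. Hence $\mathbb Z^d$ recovers from fires for all $d\ge3$, and the complement of the infinite cluster percolates for some $p>p_c$, which answers a question of Grimmett, Holroyd and Kozma. These two conclusions were known for $d\ge11$ and $d\ge9$ respectively. The main step shows that two distinct critical clusters do not run side by side along a long curve.

## 1. Introduction

Let $(\omega_p)$ be the standard increasing coupling of nearest-neighbour bond percolation on $\mathbb Z^d$. For $p>p_c$, let $I_p$ be the vertex set of the infinite cluster. Two questions ask whether a very thin infinite cluster can obstruct the space around it.

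**Recovery from fires.** In the self-destructive percolation of van den Berg and Brouwer [2], one closes all edges of the infinite cluster and then opens every edge independently with probability $\varepsilon$. The lattice *recovers from fires* if for every $\varepsilon>0$ the result percolates for some $p>p_c$. Kiss, Manolescu and Sidoravicius [3] proved that $\mathbb Z^2$ does not recover. Ahlberg, Duminil-Copin, Kozma and Sidoravicius [1] proved recovery for large $d$. With the one-arm estimate from [4, 5], their argument covers $d\ge11$.

**Percolation of finite clusters.** Let $p_{\rm fin}$ be the supremum of those $p$ for which $\mathbb Z^d\setminus I_p$ has an infinite component. Grimmett, Holroyd and Kozma [6] asked whether $p_{\rm fin}>p_c$ for all $d\ge3$, and proved it for large $d$. Bock, Damron, Newman and Sidoravicius [7] reached $d\ge10$, and Jiang and Lang [8] reached $d\ge9$.

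The method of [1] needs a one-arm exponent larger than $1$. This is false for $d=3$ and believed false for $d=4$. The method of [8] is also expected to fail for $d=3$. We settle both questions in all remaining dimensions.

**Theorem 1.** *Let $d\ge3$, $p'\in(p_c,1)$ and $a\in\mathbb N$. There is $p>p_c$ such that, almost surely, $\omega_{p'}$ contains an infinite path that stays at distance more than $a$ from $I_p$.*

**Corollary 2.** *For every $d\ge3$:*

1. *$\mathbb Z^d$ recovers from fires.*
2. *$p_{\rm fin}>p_c$, and infinite dual surfaces of plaquettes exist for some $p>p_c$.*
3. *The critical probability of $\mathbb Z^d\setminus I_p$ tends to $p_c(\mathbb Z^d)$ as $p\downarrow p_c$.*

*Proof.* On edges not touching $I_p$, the recovered configuration can be realised as $\omega_{p+\varepsilon(1-p)}$. So (1) follows by taking $p'=p_c+\varepsilon(1-p_c)$. The statement about surfaces follows from $p_{\rm fin}>p_c$ by [6, Theorem 1.2]. The rest is immediate. ∎

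### Inputs

Distances and diameters are in the sup norm, and $\Lambda_n(x)$ is the lattice box of radius $n$ about $x$. Let $\pi(r)$ be the probability at $p_c$ that the origin is joined to distance $r$. We use the following known results.

* **No percolation at criticality:** $\pi(r)\to0$. Kozma and Nitzan [9] reduced this to an inequality, which was proved in 2026 [10, 11]. See [12, 13] for expositions.
* **Surface-order large deviations** [14, 15]. Let $d\ge3$, $p'>p_c$ and $\delta>0$. For some $c>0$ and all large $n$, the following has probability at least $1-e^{-cn^{d-1}}$: the restriction of $\omega_{p'}$ to a cube of side $n$ has a cluster with at least $\theta(p')n^d/2$ vertices, and each other cluster has fewer than $\delta n^d$.
* **The Hex theorem** [16, 17]. If closed sets $C_1,C_2,C_3$ cover $[0,1]^3$, then for some $i$ a component of $C_i$ meets both faces $\{x_i=0\}$ and $\{x_i=1\}$.
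* Uniqueness of the infinite cluster, exponential decay of the cluster radius below $p_c$ [18], and the van den Berg–Kesten–Reimer (BKR) inequality for disjoint occurrence [19].

### Idea of the proof

Suppose two clusters run side by side along a long curve, which we call a seam. Gluing them along a set $K$ changes probabilities by at most $C^{|K|}$. If $K$ can be recovered from the glued configuration with $O(|K|)$ bits, then a typical configuration offers at most $C^{|K|}$ such sets.

Section 2 gives a deterministic criterion for recovering $K$. Section 3 shows that a seam would supply either too many such sets, or one such set with many spare arms, which $\pi(r)\to0$ makes too costly. Section 4 handles places where three clusters meet. Section 5 covers a neighbourhood of $I_p$ by two sets with small components. By the Hex theorem, two such sets cannot block three-dimensional space.

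Gluing three arms and counting the result goes back to Burton and Keane [20]. Lemma 3 is a form of the branching argument for important separators [21, 22]. The set $F$ in Section 3 is modelled on the principal partition of a matroid.

## 2. A counting lemma

For a vertex set $S$ in a graph, $\partial S$ is the set of edges with exactly one end in $S$. We use submodularity:
$$|\partial(S\cap S')|+|\partial(S\cup S')|\le|\partial S|+|\partial S'|.$$
For vertex sets $X,T$ in a finite graph, put
$$\lambda_X(T)=\min\{|\partial S|: S\cap T=X\cap T\}.$$
This is nondecreasing in $T$ and at most $|\partial X|$.

**Lemma 3 (sealing).** *Suppose $X$ is unknown but $X\cap T$ is known. There is a deterministic procedure that asks questions "is $v\in X$?", adding each queried vertex to $T$, with the following properties. If $T'$ is the final set, it asks at most $2\lambda_X(T')$ questions. It outputs a set $S$ that attains $\lambda_X(T')$ and whose outside neighbours all lie in $T'$.*

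*Proof.* By submodularity there is a largest minimiser $S$. While $S$ has an outside neighbour $v\notin T$, query $v$.

If $v\notin X$, then $S$ is unchanged. If $v\in X$, the minimum strictly increases, because $S$ was largest. In that case the new largest minimiser $S'$ contains $S$, since $|\partial(S\cap S')|\ge|\partial S|$ gives $|\partial(S\cup S')|\le|\partial S'|$.

So there are at most $\lambda_X(T')$ positive answers. Each vertex with a negative answer is still an outside neighbour of the final $S$, so there are at most $\lambda_X(T')$ of these too. ∎

We call this procedure *sealing $X$*. Its output satisfies:

**(S)** Every path in $X$ that meets $T'$ lies in $S$. Every connected set that meets $S$ and avoids $T'$ lies in $S$.

Now let $G$ be a finite graph with a set $T_0$ of *roots* and a set $X_0$ of *seeds*. Given disjoint vertex sets $B,P$ and a vertex $z\in P$, say that $(P,z)$ *exposes* a connected set $Q$ if there are three paths starting in $Q$:

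* one to $z$ inside $P$;
* one to $T_0$ inside $B$;
* one to $T_0$ avoiding $P\cup B$.

A set $K\supset X_0$ disjoint from $T_0$ is *$k$-traceable* if there are a set $B$ and pairs $(P_i,z_i)$, with $P_i\cap(B\cup T_0)=\emptyset$ and $z_i\in P_i\cap K$, such that:

* $|K|+|\partial B|+\sum_i(1+|\partial P_i|)\le k$;
* the components of $G[K]$ can be ordered so that each one either contains a seed or is exposed by a pair whose $z_i$ lies in an earlier component.

**Lemma 4.** *There are at most $C^k$ sets that are $k$-traceable, where $C$ depends only on the maximum degree of $G$.*

*Proof.* We give a deterministic strategy that finds $K$ with $O(k)$ yes/no questions about $K$, $B$ and the pairs.

The strategy keeps a set $T$, initially $T_0\cup X_0$. For each vertex entering $T\setminus T_0$, it asks whether that vertex lies in $B$ and whether it lies in $K$. It works in rounds. Before each round, and after the last, it repeatedly adds to $T$ all neighbours of $T\cap K$. For each newly found vertex of $K$, it asks in unary how many of the $z_i$ equal that vertex. This bookkeeping costs $O(k)$ questions in total. Each pair whose $z_i$ has been found gets one round.

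We design the round for $(P,z)$ so that:

* at its end, $T$ meets every set exposed by $(P,z)$;
* it uses $O(|\partial P|+g)$ questions, where $g$ is the increase of $\lambda_B(T)$ during the round.

This suffices, since all of $K$ is then found and the increases $g$ sum to at most $|\partial B|$.

In this round the vertices have three colours: $P$, $B$, and the remaining set $W$. We maintain a set $U$, a union of components of $G-T$, that contains every exposed set disjoint from $T$. Call the edges of $\partial U$ *ports*, and give each port the colour of its end in $T$.

*Start.* Seal $P$ in $G$, with known set $\{z\}\cup T_0\cup(T\cap B)$. Here and below, queried vertices are added to $T$. Let $S$ be the output, put $U=S\setminus T$, and ask the colours of the outside neighbours of $S$. By (S), $U$ has the required property. Since $S\cap T$ contains no vertex of $B$, we know which ports have colour $B$, and there are at most $|\partial P|$ of them.

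*Phases.* Suppose we know which ports have colour $X$, and there are $f$ of them. If $f=0$, end the round: an exposed set inside $U$ would produce a port of every colour.

Otherwise, seal $X$ in the graph formed by $G[U]$ and the ports, with the neighbours of $U$ as the known set. Let $S$ be the output. Replace $U$ by $S\setminus T$ and ask the colours of the outside neighbours of $S$ in this graph. By (S), the property of $U$ is preserved.

The minimisation defining $\lambda_X(T)$ splits over the components of $G-T$. So the boundary of $S$ in this graph has at most $f+\delta$ edges, where $\delta$ is the increase of $\lambda_X(T)$ during the phase. The phase therefore uses $O(f+\delta)$ questions. All new ports of the other two colours lie in this boundary, so one of those colours has at most $(f+\delta)/2$ ports. Use that colour in the next phase.

Summing over phases gives $\sum f\le2|\partial P|+\sum\delta$. We also have $\lambda_P(T)\le|\partial P|$ and $|\lambda_W(T)-\lambda_B(T)|\le|\partial P|$. For the second bound, replace a minimiser $S$ for either colour by the complement of $S\cup P$. Hence $\sum\delta\le3|\partial P|+2g$, as required. ∎

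## 3. Seams are short

In this section $\omega$ is critical percolation restricted to $\Lambda=\Lambda_{3L}(0)$. Constants $C$ depend only on $d$.

A *seam* consists of the following data:

* disjoint sets $A,B$, each a union of clusters of $\omega$ that reach the boundary of $\Lambda$;
* distinct vertices $\alpha_0,\dots,\alpha_n\in A$ with $\|\alpha_n-\alpha_0\|\ge L$;
* self-avoiding lattice paths $\kappa_t,\kappa'_t\subset\Lambda_{2L}(0)$ for $0\le t<n$, not necessarily open.

We require that:

1. $\kappa_t$ runs from $\alpha_t$ to $\alpha_{t+1}$ and meets $A\cup B$ only at its ends.
2. $\kappa'_t$ starts at a neighbour $w'_t$ of a vertex $w_t\in\kappa_t$, ends in $B$, and meets $A\cup B$ only at its last vertex. It may be a single vertex.
3. $\kappa_s\cap\kappa'_t=\emptyset$ for all $s,t$, and $\kappa_s\cap\kappa_t=\emptyset$ when $|s-t|\ge2$.

The vertex set $Q_t$ of $\kappa_t\cup\kappa'_t$ is called a *hub*.

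A random set $O\subset\mathbb Z^d$ is *$\eta$-sparse* if $\mathbb P(S\subset O)\le\eta^{|S|}$ for every finite $S$. A set is *$\ell$-light* if it has at most $\ell$ vertices outside $O$. A seam is $\ell$-light if all its hubs are. The set $O$ will represent places where supercritical percolation is poorly connected. On a first reading one may take $O=\emptyset$.

**Theorem 5.** *There is $\eta=\eta(d)>0$ with the following property. For every $\ell$, all sufficiently large $L$, and every $\eta$-sparse $O$ independent of $\omega$,*
$$\mathbb P(\text{there is an $\ell$-light seam})\le e^{-L^{1/5}}.$$

The proof uses integers $M\ge8$ and $s_1,\dots,s_M$, and a number $h>0$. They will be chosen in that order, independently of $L$. Put
$$r_1=1,\qquad r_{j+1}=(r_j+1)(2s_j+1)^d,\qquad \rho=r_{M+1}.$$
Declare each vertex a *ghost* with probability $h$, independently of everything else. A *sink* is a ghost or a boundary vertex of $\Lambda$.

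Sections 3.1–3.4 apply to any seam, light or not, and do not involve $O$.

### 3.1 Cutting $A$ into pieces

Let $H$ be the open graph on $A$, with one extra vertex $\mathfrak g$ joined by an edge to each sink in $A$. It is connected. Boundaries of subsets of $A$ are taken in $H$ unless stated otherwise.

The *backbone* is the 2-edge-connected component of $\mathfrak g$. Delete $\mathfrak g$ and the backbone edges, and call the remaining components *classes*. Each class has a *base* vertex incident to all its boundary edges, so it has at most $2d+1$ boundary edges. Edges between classes are backbone edges. A set with one boundary edge is cut off by a bridge, so
$$|\partial S|\ge2\quad\text{if $S\subset A$ meets two classes or contains a backbone vertex.}\tag{1}$$

Call $S\subset A$ *tight* if every strictly larger subset of $A$ has strictly larger boundary. The empty set is tight. If $S$ is tight, submodularity gives
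$$|\partial(S'\cap S)|\le|\partial S'|\quad\text{for all }S'\subset A,\text{ strictly if }S'\not\subset S.\tag{2}$$

If $S'$ is not a union of classes, replacing it by the union of the classes whose base lies in $S'$ strictly decreases its boundary. So, given a union of classes, its largest superset in $A$ with minimal boundary is again a union of classes, and is tight. Call this its *closure*.

For a union of classes $S$, let $\nu(S)$ count the classes in $S$ that contain some $\alpha_t$. Let $F$ be an inclusion-maximal maximiser of $\nu(S)-M|\partial S|$. Every union of classes $S\supset F$ satisfies
$$|\partial S|\ge|\partial F|+\nu(S\setminus F)/M,\tag{3}$$
with strict inequality if $S\ne F$. In particular $F$ is tight.

The *pieces* are the components of $H[F]$, which we call *dense*, and the classes outside $F$. If $D$ is a union of dense pieces and $S$ is any union of classes, then
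$$\nu(D\setminus S)\ge M\big(|\partial D|-|\partial S|\big).\tag{4}$$
To see this, compare $F$ with $(F\setminus D)\cup(S\cap D)$, and use $|\partial(S\cap D)|\le|\partial(S\cap F)|\le|\partial S|$.

**Lemma 6.** *Take $N$ of the vertices $\alpha_t$, lying in distinct pieces. At least $N/M$ of them are joined to $\mathfrak g$ by edge-disjoint paths, none of which uses an edge inside a piece other than its own.*

*Proof.* Suppose $N'$ of these pieces lie outside $F$. Contract each class outside $F$ to a point. Make $F$ a source of unlimited capacity, and each of the $N'$ given classes a source of capacity one.

By (3) and the max-flow min-cut theorem, there is an integral flow of value $|\partial F|$ from $F$ to $\mathfrak g$, with unit edge capacities. It can be augmented by at least $N'/M$ using the other sources. All edges of $\partial F$ carry flow outwards, so no flow path enters $F$ and each dense piece starts at least one path.

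These paths run from base to base. Keep one path for each given piece that starts one, and extend it backwards inside that piece to the given vertex. ∎

### 3.2 The skeleton

We traverse the seam in steps, starting at time $0$. Consider a step starting at time $t$. Its *window* is $\{\alpha_s:t\le s\le\min(t+\rho,n)\}$. Let $u$ be the last time at which $\alpha_u$ lies in a piece meeting the window, and let $P$ be that piece.

If $u=n$, the step is *final*. Otherwise $u\ge t+\rho$, and the next step starts at $u+1$. No piece meeting the window is visited after time $u$. Hence the windows of different steps meet disjoint families of pieces.

To each step we assign a type, an integer $r$, and an open path $\gamma\subset P$ from some $z\in\{\alpha_t,\dots,\alpha_{t+r}\}$ to $\alpha_u$.

* For the final step, $r=\min(\rho,n-t)$.
* A non-final step has *type 0* if its window meets at least two pieces. Then $r=\rho$.

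In every other step the window lies in $P$. For $1\le j\le M$, put $U_j=\{\alpha_t,\dots,\alpha_{t+r_j}\}$, and let $W_j$ be the set of vertices of $P$ at distance at least $s_j$ from $U_j$. By the choice of $r_{j+1}$, some $\alpha_s$ with $t\le s\le t+r_{j+1}$ lies in $W_j$.

* The step has *type $j$* if $P$ contains two edge-disjoint paths from $U_j$, one to $\alpha_u$ and one to $W_j$, and $j$ is the least such index. Then $r=r_j$ and $\gamma$ is the first of these paths.
* If there is no such $j$, the step is *branching*, and $r=0$.

In a branching step, max-flow min-cut gives for each $j$ a set $P^j\subset P$ that contains $U_j$, avoids $W_j\cup\{\alpha_u\}$, and is joined to $P\setminus P^j$ by a single edge. Both $P^j$ and $P\setminus P^j$ are connected. Let $e_j$ be the first time $s\ge t$ with $\alpha_{s+1}\notin P^j$. Then $t+r_j\le e_j<t+r_{j+1}$, so $e_1,\dots,e_M$ are distinct.

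The *skeleton* $K$ consists of $\alpha_0$, the hubs $Q_t,\dots,Q_{t+r-1}$ of every step, and the hub $Q_u$ of every non-final step. There are at most $|K|$ steps. Let $D$ be the union of those pieces $P$ of the steps that are dense, and put $m=|\partial D|$.

### 3.3 Many ways to enlarge the skeleton

For a set $Y$ of times, write $K_Y=K\cup\bigcup_{t\in Y}Q_t$. Call $Y$ *admissible* if it is empty or of one of the following two kinds.

**First kind.** $Y$ consists of one of the times $e_1,\dots,e_M$ from each branching step. If there are $n_{\rm br}$ branching steps, there are $M^{n_{\rm br}}$ such sets.

**Second kind.** Put $J=\lceil m/(8d+4)\rceil$ and $S_0=\emptyset$. For $i=1,\dots,J$, choose a time $t_i<n$ such that:

* $t_i$ is the last visit to some class in $D\setminus S_{i-1}$;
* $t_i$ differs by at least $2$ from all earlier choices;
* $\kappa_{t_i}$ is not a single edge belonging to $\partial S_{i-1}$.

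Let $S_i$ be the closure of the union of $S_{i-1}$ with the classes of $\alpha_{t_i}$ and $\alpha_{t_i+1}$. Put $Y=\{t_1,\dots,t_J\}$.

We have $|\partial S_{i-1}|\le(4d+2)(i-1)\le m/2$. By (4), at least $Mm/2$ visited classes are available at each stage, and the other conditions exclude at most $2m$ times. So the number of sets of the second kind is at least
$$(Mm/4)^J/J!\ge(M/4)^{m/(8d+4)}.$$

### 3.4 There are few enlarged skeletons

Let $\mathcal K_k$ be the family of all sets $K_Y$ with $|K_Y|+m\le k$, taken over all seams, all choices in the construction, and all admissible $Y$. It depends only on $\omega$ and the ghosts.

**Lemma 7.** *$\mathbb E|\mathcal K_k|\le|\Lambda|^2C^k$, where $C$ depends only on $d$.*

*Proof.* For $K\subset\Lambda$ and $x,y\in\Lambda$, form a graph from $\omega$ by opening all edges inside $K$ and attaching a pendant root to $y$ and to each boundary vertex of $\Lambda$. Let $E_k(K,x,y)$ be the event that $K$ is $k$-traceable in this graph, with seed $x$.

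This event is independent of the edges inside $K$, which are all open with probability at least $p_c^{d|K|}$. Lemma 4 therefore gives
$$\sum_{K,x,y}\mathbb P\big(E_k(K,x,y)\big)\le|\Lambda|^2C^k.\tag{5}$$

*Empty $Y$.* Use the set $B$ together with its roots, and the pairs $(P,z)$ of the steps. For a non-final step, $(P,z)$ exposes $Q_u$ through these three paths:

* $\gamma$ joins $\alpha_u$ to $z$ inside $P$.
* The end of $\kappa'_u$ is joined to a root inside $B$.
* The later paths $\kappa_s\subset K$ and the later paths $\gamma$ join $\alpha_{u+1}$ to the root at $\alpha_n$, avoiding $P\cup B$.

The starting vertex $z$ of the next step lies in the same component of $K$ as $Q_u$. Opening the edges inside $K$ adds at most $C|K|$ to the total boundary, since the pieces and $B$ are disjoint. So $E_{Ck}(K,\alpha_0,\alpha_n)$ occurs. Closing further edges only shrinks boundaries, so we also obtain:

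**(W)** This event is guaranteed by the states of the closed edges, the open edges of $B$, and the edges of the paths $\gamma$.

*First kind.* The pair $(P^j,\alpha_t)$ exposes $Q_{e_j}$. Indeed $\alpha_{e_j}\in P^j$, and $\alpha_{e_j+1}$ is joined to $\alpha_u$ in $P\setminus P^j$, from where the path continues as above. Since $|\partial P^j|\le|\partial P|+1$, the event $E_{Ck}(K_Y,\alpha_0,\alpha_n)$ occurs. Thus (5) covers these two cases.

*Second kind.* Put $Q=\bigcup_{t\in Y}Q_t$. Define $\omega'$ by first closing all edges at vertices of $Q\setminus(A\cup B)$. Then, for each $t\in Y$, open $\kappa_t$, $\kappa'_t$ and the *rung* $w_tw'_t$. No open edge of $A\cup B$ is lost and all new edges touch $Q$. Hence $E_{Ck}(K,\alpha_0,\alpha_n)$ holds for $\omega'$. We show that $\omega'$, the ghosts and $K$ determine $Q$ up to $C^k$ choices.

Let $G'$ be $\omega'$ with a pendant leaf at each sink. Put $\hat A=A\cup\bigcup_{t\in Y}\kappa_t$, and let $\hat B$ be $B\cup\bigcup_{t\in Y}\kappa'_t$ together with its leaves. The boundary of $\hat B$ in $G'$ is the set of rungs. We claim:

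**(H)** For every nonempty $S\subset\hat A$, the number of non-rung edges of $G'$ leaving $S$ exceeds $\#\{t\in Y:w_t\in S\}$.

The paths $\kappa_t$ with $t\in Y$ are disjoint. If $S\cap A=\emptyset$, each one that meets $S$ leaves it twice, and (H) follows.

Otherwise, let $\mathcal I$ be the set of $i$ such that $w_{t_i}\in S$ and no edge of $\kappa_{t_i}$ outside $H$ leaves $S$. It suffices to prove $|\partial(S\cap A)|\ge|\mathcal I|+1$ in $H$. This is clear if $\mathcal I$ is empty. For $i\in\mathcal I$ there are two possibilities.

* $\kappa_{t_i}$ is not an edge of $H$. Then both its ends lie in $S$, and they belong to different classes.
* $\kappa_{t_i}$ is an edge of $H$. Then it is a backbone edge with at least one end in $S$, and both its ends lie outside $S_{i-1}$.

In both cases $S\cap S_i\not\subset S_{i-1}$, and $|\partial(S\cap S_i)|\ge2$ by (1). By (2), the sequence
$$|\partial(S\cap S_0)|\le\dots\le|\partial(S\cap S_J)|\le|\partial(S\cap A)|$$
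increases strictly at every $i\in\mathcal I$. It is at least $2$ at the first such $i$. This proves (H).

To recover the rungs, first guess $K\cap D$. Seal $X=D\cup\bigcup_{t\in Y}\kappa_t$ in $G'$, with known set consisting of $K\cap D$ and all leaves. Every vertex of $X$ is joined to $K\cap D$ inside $X$. So the output $S^*$ contains $X$, contains no leaf, and has at most $Ck$ boundary edges.

Next guess which outside neighbours of $S^*$ lie in $\hat B$, and seal $\hat B$ with these neighbours as the known set. The output $S$ has at most $J$ boundary edges.

The set $S\cap S^*\cap\hat A$ is empty. Otherwise all non-rung edges leaving it would end outside $S$, so by (H) removing it from $S$ would decrease the boundary. Hence $w_t\notin S$ for all $t\in Y$. On the other hand, a path in $\hat B$ from $w'_t$ to a leaf meets an outside neighbour of $S^*$, so $w'_t\in S$ by (S). The boundary of $S$ is therefore exactly the set of $J$ rungs.

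We have used $O(k)$ bits. Given the rungs, there are at most $C^k$ choices for $Q$, because $|Q|\le k$ and each lattice component of $Q$ contains a rung. So $Q$ belongs to a list $\mathcal L(\omega',K)$ of at most $C^k$ sets, which also depends on $k$ and the ghosts.

Finally, $\omega$ and $\omega'$ differ only on edges touching $Q$. The expected number of sets of the second kind is thus at most
$$\sum_{K,x,y}\sum_Q C^k\,\mathbb P\big(E_{Ck}(K,x,y),\ Q\in\mathcal L(\omega,K)\big).$$
By (5), this is at most $|\Lambda|^2C^k$ after enlarging $C$. ∎

### 3.5 Proof of Theorem 5

Fix $C_0=C_0(d)$ that serves both in Lemma 7 and in (5) applied to the events $E_{Ck}$ of (W). Put $\eta=(6C_0)^{-2}$ and
$$\varepsilon_0=\frac1{10\ell(\rho+1)},\qquad \varepsilon_j=\frac1{10\ell M(r_j+1)}\quad(1\le j\le M).$$
We show that for any $M$, with suitable $s_1,\dots,s_M,h$ and large $L$, the following hold with probability at least $1-e^{-L^{1/5}}$.

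* **(a)** Every connected set of $\omega$ with at most $L^{1/4}$ open boundary edges and at most $L^{1/4}$ ghosts has fewer than $L^{1/2}$ vertices.
* **(b)** For all $k\ge L^{1/4}$, we have $|\mathcal K_k|\le(3C_0)^k$, and each member of $\mathcal K_k$ has at most $k/2$ vertices in $O$.
* **(c)** For all $k\ge L^{1/4}$ and $0\le j\le M$, each skeleton with $|K|+m=k$ has at most $\varepsilon_jk$ steps of type $j$.

For (a), a connected set is determined by one of its vertices and its open boundary edges. Given $\omega$, there are at most $\exp(CL^{1/4}\log L)$ candidates. A candidate with at least $L^{1/2}$ vertices has so few ghosts with probability at most $\exp(-hL^{1/2}/8)$.

For (b), Markov's inequality bounds the failure probability of the first assertion by $|\Lambda|^23^{-k}$. Since $O$ is independent of $\mathcal K_k$, the second fails with probability at most $|\Lambda|^2C_0^k2^k\eta^{k/2}=|\Lambda|^23^{-k}$.

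For (c) with $j\ge1$, each step of type $j$ supplies an open path from a vertex of $K$ to distance $s_j$. These paths start at distinct vertices. They are edge-disjoint from each other and from the witness (W). Summing over $K,x,y$ and over the set of starting vertices, the BKR inequality bounds the failure probability by
$$|\Lambda|^2(2C_0)^k\,\pi(s_j)^{\varepsilon_jk}.$$
The number $\varepsilon_j$ does not depend on $s_j$. So we can choose $s_1,\dots,s_M$ successively to make each bound at most $|\Lambda|^23^{-k}$.

For $j=0$, the window of each step of type 0 lies in $K$ and meets a piece that is not the piece $P$ of any step. These pieces are distinct for distinct steps. If there are more than $\varepsilon_0k$ such steps, Lemma 6 gives at least $\varepsilon_0k/M$ open paths from distinct vertices of $K\subset\Lambda_{2L}(0)$ to distinct sinks. They are edge-disjoint from each other and from (W). The failure probability is at most
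$$|\Lambda|^2(2C_0)^k\big(\mathbb P_{p_c}(0\text{ is joined to a ghost})+\pi(L)\big)^{\varepsilon_0k/M}.$$
Critical clusters are finite, so this is at most $|\Lambda|^23^{-k}$ for small $h$ and large $L$. Summing over $k\ge L^{1/4}$ gives the stated probability for (a)–(c).

Now assume (a)–(c), and suppose an $\ell$-light seam exists. Build its skeleton and put $k=|K|+m$.

The union of $K$ and the pieces $P$ is lattice-connected and has diameter at least $L$. If $k<L^{1/4}$, then by (a) it has at most $k+kL^{1/2}<L$ vertices, which is impossible. So $k\ge L^{1/4}$.

Let $Y$ be admissible and put $k'=|K_Y|+m$. Since $|Y|\le k$ and hubs are light, (b) gives $k'\le k+\ell k+k'/2$. Thus $k'\le4\ell k$. Each set $K_Y$ arises from at most $2^{4\ell k}$ sets $Y$, because the vertices $\alpha_t$ with $t\in Y$ are distinct and lie in $K_Y$. Combining (b) with the counts of Section 3.3,
$$\max\big\{M^{n_{\rm br}},\,(M/4)^{m/(8d+4)}\big\}\le(6C_0)^{4\ell k}.$$
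Choose $M=M(d,\ell)$ so large that this forces $m\le k/10$ and $\ell n_{\rm br}\le k/10$.

Let $n_j$ be the number of steps of type $j$. By (b) and (c),
$$\begin{aligned}\frac k2\le m+|K\setminus O|&\le m+1+\ell\Big(n_{\rm br}+\sum_{j=1}^M(r_j+1)n_j+(\rho+1)(n_0+1)\Big)\\&\le\frac{4k}{10}+1+\ell(\rho+1).\end{aligned}$$
Since $k\ge L^{1/4}$, this is false for large $L$. ∎

## 4. Triple points

Let $\omega$ be critical percolation on $\mathbb Z^d$. Decrease $\eta$ if necessary so that $\eta\le1/(8d)$. Let $O$ be $\eta$-sparse, independent of $\omega$, and of finite range of dependence. Fix $\ell$. For every vertex $x$,
$$\mathbb P(\text{an $\ell$-light self-avoiding path with $n$ vertices starts at }x)\le(4d)^n\eta^{n-\ell}\le\eta^{-\ell}2^{-n}.\tag{6}$$

Call $x$ *rough* if $\Lambda_{3L}(x)$ contains an $\ell$-light seam centred at $x$, or an $\ell$-light self-avoiding path with at least $L/10$ vertices. For large $L$ this has probability at most $2e^{-L^{1/5}}$.

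Given $y$ and $R\gg L$, a *crossing cluster* is a cluster of $\omega$ restricted to $\Lambda_{3R}(y)$ that reaches the boundary of that box. Call $x\in\Lambda_R(y)$ a *triple point* if $\Lambda_{3L}(x)$ meets three distinct crossing clusters. Let $\mathcal B(y)$ be the event that some lattice path in $\Lambda_R(y)$, from $y$ to the boundary, consists entirely of rough points and triple points.

**Proposition 8.** *For every sufficiently large $L$ there is $c>0$ such that $\mathbb P(\mathcal B(y))\le e^{-cR}$ for all $y$ and all large $R$.*

*Proof.* From such a path extract $x_1=y,x_2,\dots,x_N$, where $N=\lfloor R/(10L)\rfloor$ and $x_{i+1}$ follows the last visit to $\Lambda_{10L-1}(x_i)$. These points are at mutual distance at least $10L$, and consecutive ones are at distance exactly $10L$. There are at most $(21L)^{dN}$ such sequences. Write $\Delta_i=\Lambda_{3L}(x_i)$, and let $0<\varepsilon\le\delta$ be small. There are three cases.

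*At least $N/2$ of the $x_i$ are rough.* By independence, this has probability at most
$$(21L)^{dN}2^N\big(2e^{-L^{1/5}}\big)^{N/2}.$$
Fix $L$ so large that this is exponentially small in $N$.

*At least $\varepsilon N$ crossing clusters meet $\bigcup_i\Delta_i$.* By the BKR inequality, this has probability at most
$$(21L)^{dN}2^{(7L)^dN}\pi(R)^{\varepsilon N}.$$
For any fixed $\varepsilon$, this is exponentially small once $R$ is large.

*At least $N/2$ of the $x_i$ are triple points, and fewer than $\varepsilon N$ crossing clusters meet $\bigcup_i\Delta_i$.* In each of these clusters choose a seed lying in $\bigcup_i\Delta_i$, and attach a pendant root to it. Listed in the order of the boxes, the seeds form a sequence of at most $\varepsilon N$ points with total displacement $O(LN)$, starting from $y$. So the seed set belongs to a deterministic family of size at most $e^{\varepsilon'N}$, where $\varepsilon'\to0$ as $\varepsilon\to0$.

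A random colouring shows that the clusters can be given three colours so that at least $N/9$ of the boxes $\Delta_i$ meet all three. Let $K$ consist of the seeds and any $\lceil\delta N\rceil$ of these boxes. After opening the edges inside $K$, this set is $C_L\delta N$-traceable, where $C_L$ depends only on $d$ and $L$. To see this, take for $B$ the clusters of the third colour with their roots, and for $(P_i,z_i)$ the clusters of the first colour with their seeds.

As in (5), the expected number of pairs consisting of a seed set from the family and such a traceable set is at most $e^{\varepsilon'N}C^{C_L\delta N}$. We have found at least $(10\delta)^{-\delta N}$ such pairs. Choose $\delta$ small, and then $\varepsilon$ small. By Markov's inequality this case also has exponentially small probability. ∎

## 5. Proof of Theorem 1

### 5.1 Blocks and parameters

Let $\xi$ be a $p'$-percolation independent of $(\omega_p)$. We first find the required path in $\xi$.

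A *block* is a cube $bz+[0,b]^d\subset\mathbb R^d$ with $z\in\mathbb Z^d$. Its *enlargement* is the concentric cube of side $3b$. A block is *good* if $\xi$ restricted to it has a cluster of at least $\theta(p')b^d/2$ vertices, and $\xi$ restricted to its enlargement has only one cluster of that size or more. Otherwise it is *bad*. The large clusters of two touching good blocks are connected inside the enlargement of either block. For large $b$, a block is bad with probability at most $e^{-cb^{d-1}}$.

Let $O$ be the set of lattice points on the one-dimensional faces of bad blocks. Each vertex lies in at most $2^d$ blocks, and each block contributes at most $Cb$ points to $O$. In any family of blocks, a fraction at least $4^{-d}$ have disjoint enlargements. Therefore
$$\mathbb P(S\subset O)\le2^{d|S|}\exp(-c'b^{d-2}|S|).$$
Since $d\ge3$, we can fix $b$ so large that $O$ is $\eta$-sparse.

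Put $\ell=6d(a+3b)$ and fix $L$ as in Proposition 8, applied to $\omega_{p_c}$. For $q<p_c<p$, call a vertex $y$:

* *spoiled* if $\omega_p$ and $\omega_q$ differ somewhere in $\Lambda_{20R}(y)$;
* *defective* if $\mathcal B(y)$ occurs, or $\omega_p$ and $\omega_q$ differ somewhere in $\Lambda_{30R}(y)$.

Fix $R$ large, and then $q$ and $p$ close to $p_c$, so that each vertex is defective with probability at most $R^{-2d}$.

### 5.2 Three colours

Let $V$ be the union of the $\omega_q$-clusters of diameter greater than $10R$, and enumerate these clusters. Call a block *occupied* if it is within distance $a+b$ of $V$. Let $\Sigma$ be the union of the occupied blocks and the bad blocks. Let $\Sigma'$ be the union of those components of $\Sigma$ that contain an occupied block.

For each vertex $x$, choose a lattice path $\tau(x)$ from $x$ to $V$ that minimises first the number of vertices outside $O$, and then the length. By fixing an optimal first step at each vertex, we arrange that two such paths coincide once they meet. The *label* of $x$ is the index of the cluster where $\tau(x)$ ends.

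If $x\in\Sigma'$, then $\tau(x)$ is $\ell/3$-light. Indeed, from a bad block one can walk to a corner, follow the edges of bad blocks to an occupied block, and then walk to $V$.

A *cell* is a vertex, edge, unit square or unit cube of $\mathbb Z^3\times\{0\}^{d-3}$. Its label is the largest label of its vertices. A cell is *mixed* if it is a face of an edge or square that has a strictly larger label and has all its vertices in $\Sigma'$. Colour each cell by the first rule that applies:

* *red*, if it is mixed or has a spoiled vertex;
* *white*, if it is a cube or has a vertex outside $\Sigma$;
* *blue*, otherwise.

A *chain* is a sequence of distinct cells such that, of any two consecutive cells, one is a face of the other.

**Lemma 9.** *The probability that a given cell belongs to a red chain or a blue chain of diameter at least $n$ decays exponentially in $n$.*

*Proof for blue chains.* All vertices of a blue chain lie in one component of $\Sigma$. If that component is not in $\Sigma'$, it consists of bad blocks, and a long chain forces a long path in $O$. This is exponentially unlikely by (6).

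If the component is in $\Sigma'$, then consecutive cells have equal labels, since otherwise the smaller cell would be mixed. So every cell has a vertex whose path $\tau$ ends in one fixed $\omega_q$-cluster. Stop the chain when it first reaches distance $n/3$ from the given cell. Within distance $O(n)$ of that cell, there is then either a light path or an $\omega_q$-cluster of diameter at least $n/10$. Both are exponentially unlikely, by (6) and because $q<p_c$.

*Proof for red chains.* We claim that every vertex $y$ of a red chain of diameter at least $5R$ is defective. We may assume that $\omega_p=\omega_q$ on $\Lambda_{30R}(y)$. Then the red cells within distance $10R$ of $y$ are mixed vertices and mixed edges. So a lattice path of mixed edges runs from $y$ to distance $2R$.

Let $x\in\Lambda_R(y)$ be a vertex of this path, and suppose that $x$ is neither rough nor a triple point. Follow the path from $x$ until it reaches distance $\lceil3L/2\rceil$ from $x$, and call this portion $\sigma$. Each edge of $\sigma$ is mixed. So one of its endpoints has a neighbour in $\Sigma'$ whose label exceeds the labels of both endpoints.

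The paths $\tau$ of these neighbours and of the vertices of $\sigma$ are light. Since $x$ is not rough, each has fewer than $L/10$ vertices, and so lies in $\Lambda_{2L}(x)$. Since $x$ is not a triple point, only two labels occur among them. Hence all vertices of $\sigma$ have the smaller label, and all the chosen neighbours have the larger one. Let $A$ and $B$ be the two corresponding clusters, intersected with $\Lambda_{3L}(x)$.

Let $\alpha_0$ be the end of $\tau(x)$. Given $\alpha_t$, let $v$ be the last vertex of $\sigma$ whose path $\tau$ ends at $\alpha_t$. Stop if $v$ is the end of $\sigma$. Otherwise let $v'$ be the next vertex, and define:

* $\alpha_{t+1}$ to be the end of $\tau(v')$;
* $\kappa_t$ to consist of $\tau(v)$, the edge $vv'$, and $\tau(v')$;
* $\kappa'_t$ to be the path $\tau$ of the neighbour chosen for $vv'$.

Paths $\tau$ with different ends are disjoint, so these data form an $\ell$-light seam centred at $x$. This contradicts the assumption that $x$ is not rough. Thus $\mathcal B(y)$ occurs, which proves the claim.

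The events that given vertices are defective are independent when the vertices are at mutual distance at least $100R$. Extract such vertices from the chain as in Proposition 8. There are at most $(201R)^d$ choices per vertex, and each vertex is defective with probability at most $R^{-2d}$. For large $R$ this gives exponential decay. ∎

### 5.3 Conclusion

In the barycentric subdivision of the cubical complex, each cell corresponds to a vertex. Assign to a cell the closed set of points at which its barycentric coordinate is largest. These regions have bounded diameter and cover $\mathbb R^3$. Two regions meet only if one cell is a face of the other. Give each region the colour of its cell.

By Lemma 9 and the Borel–Cantelli lemma, almost surely only finitely many cells belong to a red or blue chain whose diameter is at least half their distance from the origin. Consider the topological cubes
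$$\Gamma_N=\{x\in\mathbb R^3:0\le x_1\le N,\ |x_2|,|x_3|\le N_0+x_1\}.$$
A connected set joining two opposite lateral faces contains a point $x$ with $\|x\|\ge N_0$, and has diameter at least $\|x\|$. So for a sufficiently large random $N_0$ and every $N$, neither the red set nor the blue set joins two opposite lateral faces of $\Gamma_N$.

By the Hex theorem, the white set joins $\{x_1=0\}$ to $\{x_1=N\}$ in $\Gamma_N$ for every $N$. Hence there is an infinite white chain.

Discard the cubes from this chain. Each remaining cell has an unspoiled vertex outside $\Sigma$, and consecutive such vertices are within distance $1$. A block containing such a vertex is good and unoccupied. It is also at distance more than $a+b$ from $I_p$. Indeed, $\omega_p=\omega_q$ within distance $20R$ of the vertex, so a point of $I_p$ that close would belong to $V$.

We obtain an infinite connected family of good blocks whose enlargements are at distance more than $a$ from $I_p$. So, almost surely, $\xi$ contains an infinite path at distance more than $a$ from $I_p$.

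It remains to replace $\xi$ by $\omega_{p'}$. Let $\mathcal C$ be the $\omega_p$-cluster of the origin. Conditionally on $\mathcal C$, the restriction of $\omega_{p'}$ to edges not touching $\mathcal C$ is Bernoulli percolation with parameter $p'$, exactly as for $\xi$. When $\mathcal C$ is infinite, it equals $I_p$. The event in Theorem 1 therefore has probability at least $\theta(p)>0$. It is translation invariant, so it has probability one. ∎
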